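# Contact resistance and the acoustic heat current in mass-disordered harmonic crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two and three dimensional harmonic crystals with bounded random masses, binary masses included, whose end faces are fixed and coupled to Langevin baths. We prove an asymptotic formula for the transmission of low frequency phonons: its inverse is the sum of two contact resistances and a Rayleigh bulk resistance, with explicit coefficients. The formula holds for individual samples, at fixed disorder strength, on all polynomial scales beyond the mean free path. It follows that frequencies below a small negative power of the length $N$ carry a current asymptotic to an explicit constant times $N^{-4/5}$ in two dimensions and $N^{-5/6}$ in three. The conductivity therefore diverges, and making the contacts more opaque by a power of the frequency does not remove the divergence. For quantum baths at low temperature we obtain the whole conductance. For classical baths we do not bound the additional current carried by higher frequencies.

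## I. Introduction

When anharmonicity is neglected, two things limit the flow of heat through a crystal: scattering by mass defects and reflection at the contacts. For a slab of length $N$ one writes the current per bond as $J\sim N^{-\mu}$. Fourier's law corresponds to $\mu=1$, and the conductivity $\kappa=NJ/\Delta T$ diverges if $\mu<1$.

Chaudhuri, Kundu, Roy, Dhar, Lebowitz and Spohn [1,2] argued that fixed boundaries reflect long waves strongly enough to give $J\sim N^{-1}$ in three dimensions and $J\sim N^{-1}(\ln N)^{-1/2}$ in two. Their numerical exponent was close to $0.75$ in both cases, and they suggested that larger systems were needed. Here we determine the low frequency transmission of the same model rigorously, including its prefactor. The result rules out both predictions and replaces them by an explicit law for the acoustic current.

**One dimension:** For the disordered chain the exponent is known to depend on the boundary conditions. It is $3/2$ for fixed ends [3,4] and $1/2$ for free ends [5]. Transmission there is cut off by localization, and there is no diffusive range.

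**Kinetic theory:** In higher dimensions Rayleigh scattering gives a mean free path $\ell\sim\omega^{-(d+1)}$. The Boltzmann equation has been derived for weak mass disorder on the kinetic time scale [6], and lower bounds are known on the spatial extent of low lying acoustic modes [7]. The modes that matter for fixed boundaries have $N/\ell\to\infty$, so they lie beyond the kinetic scale.

**Diffusion at weak disorder:** For the Anderson model, diffusion somewhat beyond the kinetic time was proved in [8,9]. Recent preprints report extended states [10], finite volume delocalization [11] and diffusion [12] in $d\ge3$, and localization in $d=2$ [13]. They concern isolated systems.

Our proof follows the scheme of [10], as explained in [11]. Disorder is added while an artificial damping is removed, an idea that goes back to [14]. Along this flow one controls the fourth moments of the Green's function, its entrywise square, and the inverse of a network Laplacian built from its squared modulus. Networks of scattering ports and their one-site updates are used in [13], and the damped sites are the voltage probes of [15]. These ideas are not ours, although we use no theorem from those papers. We add three things:

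- The baths become nodes of the network, and their effective resistance is followed, with vanishing relative error, down to zero damping.
- We treat the acoustic band edge and the reflecting walls, in $d=2$ as well as $d=3$.
- We use an interpolation that applies directly to any bounded mass distribution.

Section II defines the model and the tools. Section III gives the physical argument and states the theorems. The proofs are in Sec. IV, and Sec. V compares the results with [1]. Two deterministic estimates are left to the appendices.

## II. Model and methods

Let $d=2$ or $3$, $\Lambda=\{1,\dots,N\}\times(\mathbb Z/N\mathbb Z)^{d-1}$ and $N'=N^{d-1}$. Each site has a scalar displacement and a mass $m_x$. The masses are independent and identically distributed in a compact subset of $(0,\infty)$, with mean $1$ and variance $\Delta^2>0$. We write $\mathcal M=\mathrm{diag}(m_x)$.

The force matrix $\mathcal V$ is the nearest neighbor Laplacian with unit springs and zero displacement on the walls $x_1=0,N+1$. This is the fixed boundary condition of [1] with $k'=k$. The faces $L=\{x_1=1\}$ and $R=\{x_1=N\}$ are coupled to the baths. We denote by $P_S$ the projection on a set $S$ of sites, and put $P=P_L+P_R$.

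A bath contributes a self-energy $\Sigma(\omega)$ with $\Gamma=\operatorname{Im}\Sigma>0$. For white noise baths $\Sigma=i\gamma\omega$. The transmission and the current per bond are [3,16]

$$
T_N(\omega)=\frac{4\Gamma^2}{N'}\|P_LGP_R\|_{\rm HS}^2,\qquad G=(\mathcal V-\omega^2\mathcal M-\Sigma P)^{-1},\tag{1}
$$

$$
J=\frac{\Delta T}{2\pi}\int_0^\infty T_N(\omega)\,d\omega .\tag{2}
$$

We take $\Delta T>0$ and do not average over disorder. For quantum baths with $\Sigma=i\gamma\omega$, the linear thermal conductance per bond at temperature $\Theta$ is [16]

$$
\mathcal K_N(\Theta)=\frac1{2\pi}\int_0^\infty T_N(\omega)\,\phi(\omega/\Theta)\,d\omega,\qquad \phi(y)=\frac{y^2}{4\sinh^2(y/2)},\tag{3}
$$

in units with $\hbar=k_B=1$.

**Resistor networks:** Let $G=(H-i\hat\eta)^{-1}$, where $H-\mathcal V$ is real and diagonal and $\hat\eta=\mathrm{diag}(\eta_a)\ge0$ is positive on both faces. The inverse exists, since a null vector would vanish on $L$ and then on each successive layer. The matrix $G$ is symmetric and obeys the Ward identity

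$$
\operatorname{Im}G=G\hat\eta G^*=G^*\hat\eta G,\qquad \|\hat\eta^{1/2}G\hat\eta^{1/2}\|\le1 .\tag{4}
$$

Thus $1+2i\hat\eta^{1/2}G\hat\eta^{1/2}$ is unitary, and in particular $T_N\le1$.

On the sites with $\eta_a>0$ define the energy

$$
\mathcal E(u)=\tfrac12\sum_{a,b}\eta_a\eta_b|G_{ab}|^2(u_a-u_b)^2 .\tag{5}
$$

The real voltage $u$ is required to be constant on $L$ and zero on $R$, so $L$ is a single node and $R$ is grounded. We identify quadratic forms with their matrices and write $X=\mathcal E^{-1}$, so that $X(f)=\sup_u\langle f,u\rangle^2/\mathcal E(u)$. The entry $X_{LL}$ is the effective resistance between the baths. When only the faces absorb, $X_{LL}=4/(N'T_N)$.

**Conventions:** The small parameter is $\omega$, except in Theorems 2 and 3, where it is $1/N$.

- A quantity is *negligible* if it is $O(\omega^D)$ for every $D$.
- An event has *overwhelming probability* if its complement has negligible probability.
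- $A\prec B$ means that for each $\zeta>0$, $|A|\le\omega^{-\zeta}B$ with overwhelming probability.
- $A\simeq B$ means $A=(1+O(\omega^c))B$ for some $c>0$.

In [1] exactly half of the masses equal $1+\Delta$ and the rest equal $1-\Delta$. For independent fair choices and even $N$ this event has probability at least $cN^{-d/2}$. All our theorems therefore hold for that ensemble too.

**Concentration:** We use the matrix Freedman inequality [17] in the following form. Let $M$ be a matrix martingale started at zero, with dimensions polynomial in $1/\omega$. Suppose its jumps have norm at most $j$, and the predictable brackets $\langle M,M^*\rangle$ and $\langle M^*,M\rangle$ have norm at most $v$. Then

$$
\sup_t\|M_t\|\prec\sqrt v+j .\tag{6}
$$

The continuous time statement follows from the discrete one by sampling on fine grids. Vectors and sums of independent terms are special cases.

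## III. Heat conduction with fixed boundaries: general considerations

Put $\nu_2=1/4$ and $\nu_3=1/(4\pi)$. Three heuristic observations suggest the answer.

(i) The mean free path is $\ell\approx(\nu_d\Delta^2\omega^{d+1})^{-1}$. For $N\gg\ell$, diffusion through the bulk gives a transmission $4/(d\Delta^2\omega^2N)$.

(ii) A long wave has amplitude $O(\omega)$ next to a fixed wall. A single contact therefore transmits only $8\nu_d\gamma\omega^{d+1}/d$.

(iii) Contact and bulk resistances add in series [18]. They are comparable at

$$
\omega_c=(\nu_d\gamma\Delta^2N)^{-1/(d+3)},
$$

which is far above the ballistic threshold $N^{-1/(d+1)}$.

In [1] the modes with $\ell<N$ were taken to contribute $O(1/N)$. However, their contribution $N^{-1}\int\omega^{-2}d\omega$ is dominated by its lower cutoff, and (iii) places that cutoff at $\omega_c$. The following theorem makes (i)–(iii) exact.

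**Theorem 1.** *Fix $\varepsilon_0\in(0,1)$ and suppose that*

$$
\omega^{-d-1-\varepsilon_0}\le N\le\omega^{-1/\varepsilon_0},\qquad |\Sigma|\le\omega/\varepsilon_0,\qquad N'\Gamma\omega^d\ge\omega^{-\varepsilon_0}.\tag{7}
$$

*Then, uniformly under (7) and with overwhelming probability,*

$$
T_N(\omega)\simeq\frac4d\left[\frac1{\nu_d\Gamma\omega^d}+\Delta^2\omega^2N\right]^{-1}.\tag{8}
$$

For white noise baths the last two conditions in (7) follow from the first after decreasing $\varepsilon_0$.

**Theorem 2.** *Let $\Sigma=i\gamma\omega$ and fix $0<\alpha<1/(d+3)$. Let $J_{\rm ac}$ be the part of (2) with $\omega\le N^{-\alpha}$. With overwhelming probability,*

$$
J\ \ge\ J_{\rm ac}\simeq\frac{2\,(\nu_d\gamma)^{1/(d+3)}}{d(d+3)\sin\frac{\pi}{d+3}}\;\frac{\Delta T}{(\Delta^2N)^{(d+2)/(d+3)}} .\tag{9}
$$

*More generally, suppose that $|\Sigma|=O(\omega)$ and $\Gamma\asymp\omega^r$ as $\omega\to0$, for some $r\ge1$. Then $\kappa\ge cN^{1/(d+r+2)}$ with overwhelming probability.*

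**Theorem 3.** *For quantum baths with $\Sigma=i\gamma\omega$ and $N^{-1/(d+2)+\varepsilon_0}\le\Theta\le N^{-\varepsilon_0}$, with overwhelming probability,*

$$
\mathcal K_N(\Theta)\simeq\frac{2}{\pi d\,\Delta^2N\omega_c}\int_0^\infty\frac{y^{d+1}}{1+y^{d+3}}\,\phi\Big(\frac{y\,\omega_c}{\Theta}\Big)\,dy .\tag{10}
$$

## IV. Derivation of the results

We first replace the disorder, away from the walls, by uniform damping (Sec. IV A). We compute the resistance of the resulting network (Sec. IV B). We then restore the disorder and show that this resistance is preserved (Sec. IV C).

Fix $\varepsilon>0$, small compared with $\varepsilon_0$. Constants $C$ in exponents $\omega^{-C\varepsilon}$ depend only on $d$. The potential $V_x=\omega^2(m_x-1)$ has mean zero and variance $\lambda^2=\Delta^2\omega^4$. With $g_z(x)$ the Green's function of $\mathbb Z^d$ (Appendix A), set

$$
\begin{gathered}
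g=g_{\omega^2+i0}(0),\qquad \rho=\operatorname{Im}g\simeq\nu_d\omega^{d-2},\qquad z_0=\omega^2+\lambda^2g,\qquad \eta=\lambda^2\rho,\\
\ell=\omega/\eta,\qquad \ell_\pm=\ell\,\omega^{\mp\varepsilon},\qquad p=\eta\rho,\qquad \beta=\omega^{\varepsilon/50},\\
\mathcal C=\tfrac2dN'\Gamma\omega^2\rho,\qquad \sigma=\frac{p\ell^2}d=\frac1{d\Delta^2\omega^2},\qquad \mathcal R=\frac2{\mathcal C}+\frac N{\sigma N'} .
\end{gathered}
$$

Theorem 1 is the statement $4/(N'T_N)\simeq\mathcal R$. By (7), $\mathcal R\le C\omega^{\varepsilon_0}$.

### A. The damped crystal

The *depth* of a site is its distance to the nearer wall. Let $\mathcal B$ be the sites of depth at most $n_0=\lceil\omega^{-1-\varepsilon}\rceil$, and let $\mathcal I$ be the rest. Define

$$
\mathcal G=(\mathcal V-z_0)^{-1},\qquad G^0=(\mathcal V-z_0-W)^{-1},\qquad W=(V-\lambda^2g)P_{\mathcal B}+\Sigma P .
$$

Thus $G^0$ has the true masses in $\mathcal B$ and the damping $\eta$ in $\mathcal I$.

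By the method of images and (A3), up to a negligible error,

$$
\mathcal G_{xy}=g_{z_0}(x-y)-g_{z_0}(x-y^*).\tag{11}
$$

Here $y^*$ is the mirror image of $y$ closest to $x$, and transverse differences are taken to be shortest. By (A4), $|\mathcal G_{xy}|\prec1$, and

$$
\text{each plane } y_1=\text{const contributes}\prec\omega^{d-3}\text{ to }\|\mathcal G\delta_x\|^2.\tag{12}
$$

For $x\in\mathcal I$ let $c_{xL}=\eta\Gamma\|P_LG^0\delta_x\|^2$ be the conductance from $x$ to the left bath. Let $\bar c_{xL}$ be the same expression with $\mathcal G$ in place of $G^0$. It depends only on $x_1$.

**Lemma 1.** *With overwhelming probability, the following hold for $x,y\in\mathcal I$.*

(a) $|G^0_{xy}|\prec1$, $\ |G^0_{xx}-g|\prec\omega^{\varepsilon/2}\rho$, *and* $\lambda\|(G^0-\mathcal G)\delta_x\|\prec\omega^{1/2-\varepsilon}$.

(b) $\lambda^2\sum_{y\in\mathcal I}|G^0_{xy}|^4\prec\omega^{2-4\varepsilon}\rho^2$ *and* $\lambda^2\|\operatorname{Re}G^0\delta_x\|^2\le2/3$.

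(c) $c_{xL}\prec\omega^{2-2\varepsilon}p$ *and* $\bar c_{xL}\le C\mathcal C/(N'\ell)$. *Also* $\sum_x\bar c_{xL}\simeq\mathcal C$ *and* $\sum_x|c_{xL}-\bar c_{xL}|\le\omega^c\mathcal C$. *The same holds at $R$.*

(d) *For any two sites of $\Lambda$, one of which has depth at least $\ell_+$, the difference $G^0_{xy}-g_{z_0}(x-y)$ is negligible. Entries joining sites of depth at most $2\ell_+$ at opposite walls are negligible.*

*Proof.* As in [9], we factor the resolvent. Write $\mathcal G=AUA$, where $A=|\mathcal V-z_0|^{-1/2}$ and $U$ is a unitary commuting with $A$. By (A6),

$$
\|A\delta_x\|\prec1,\qquad \|PA\|\prec1,\qquad \|P_{\mathcal B}A\|\prec n_0 .
$$

The random part of $AWA$ is a sum of independent matrices with variance $\prec\omega^4n_0^2$. Hence (6) gives

$$
\|AWA\|\prec\omega^2n_0+\omega^4n_0^2+\omega\prec\omega^{1-\varepsilon}.
$$

Now $G^0=A(U^{-1}-AWA)^{-1}A$ and $\|A\|\le\eta^{-1/2}$. This gives $\|G^0\|\le2/\eta$, the last bound in (a), and

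$$
\|P(G^0-\mathcal G)\delta_x\|\prec\omega^{1-\varepsilon}.\tag{13}
$$

In each entry of $G^0-\mathcal G$, the terms of order at least two in $W$ total $\prec\omega^{2-2\varepsilon}$. For $x,y\in\mathcal I$, the parts of $(\mathcal GW\mathcal G)_{xy}$ coming from $V$, $\lambda^2g$ and $\Sigma$ are respectively

$$
\prec\omega^2(n_0\omega^{d-3})^{1/2},\qquad \prec\omega^4n_0\omega^{d-3},\qquad \prec\omega^d,
$$

by (6), (12) and (A7). Therefore $|G^0_{xy}-\mathcal G_{xy}|\prec\omega^{1/2-\varepsilon}\rho$. By (A1) and (A4), $|\mathcal G_{xx}-g|\prec\omega^{\varepsilon/2}\rho$. This proves (a).

For (b), (A4) gives $\lambda^2\sum_y|\mathcal G_{xy}|^4\prec\omega^2\rho^2$. For $G^0-\mathcal G$ we multiply the square of the entrywise bound by the square of the row bound. Next,

$$
2\|\operatorname{Re}\mathcal G\delta_x\|^2=\eta^{-1}\operatorname{Im}\mathcal G_{xx}+\operatorname{Re}(\mathcal G^2)_{xx}.
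$$

The bound on $\mathcal G_{xx}-g$ remains valid when $z_0$ is moved by at most $\eta/2$. Cauchy's estimate then gives $|(\mathcal G^2)_{xx}|\prec\omega^{\varepsilon/2}\lambda^{-2}$. So $\lambda^2\|\operatorname{Re}\mathcal G\delta_x\|^2\simeq1/2$, and (a) transfers this to $G^0$.

The two pointwise bounds in (c) follow from (A7) and (13). The sum of $\bar c_{xL}$ over all of $\Lambda$ would be $\Gamma\operatorname{Tr}(P_L\operatorname{Im}\mathcal G)\simeq\mathcal C$, by (11) and (A2). By (A7), the sites of $\mathcal B$ contribute a fraction $\prec\omega^{2-\varepsilon}$ of this sum. Finally,

$$
\eta\|P_L(G^0-\mathcal G)\|_{\rm HS}^2\prec\eta\|AW\mathcal G\|_{\rm HS}^2\prec N'\big(\omega^4n_0\rho+\omega^8n_0^3\rho+\omega^{d+2}\big)\prec N'\omega^{d+1-\varepsilon}.
$$

Here we used (6) for the random part, together with $\eta\|\mathcal G\delta_w\|^2\le C\rho$ and $\operatorname{Tr}(P\operatorname{Im}\mathcal G)\le CN'\omega^d$. The Cauchy–Schwarz inequality completes the proof of (c).

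The first claim of (d) follows from $G^0-\mathcal G=G^0W\mathcal G$ and (A3). For the second, let $\chi$ be the indicator of the left half of the slab. Then $[\chi,G^0]=G^0[\mathcal V,\chi]G^0$ involves only the middle bonds, to which the first claim applies. ∎

From now on we fix masses in $\mathcal B$ for which these bounds hold.

### B. The resistance of the initial network

Let $\mathcal E_0$ be the form (5) for $G^0$, and let $X_0$ be its inverse. The conductances inside $\mathcal I$ are $c_{xy}=\eta^2|G^0_{xy}|^2$. By (4), the total conductance at $x\in\mathcal I$, including $c_{xx}$, is $\eta\operatorname{Im}G^0_{xx}\simeq p$.

**Lemma 2.** *We have $(X_0)_{LL}\simeq\mathcal R$. For $f$ supported in $\mathcal I$,*

$$
X_0(f)\le\frac{1+\beta^{14}}{p}\|f\|_2^2+\beta^{14}\|f\|_1^2 .\tag{14}
$$

*Proof.* **A Poincaré inequality.** Divide $\Lambda$ into a grid of boxes with sides between $\ell_-/2$ and $\ell_-$. Call a box *deep* if all its sites have depth at least $100\ell_-$. Let $B(x)$ be the deep box nearest to $x$ in the same column, and let $u_B$ be the mean of $u$ on $B$. We claim that

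$$
p\sum_{x\in\mathcal I}(u_x-u_{B(x)})^2+p\ell^d\sum_{B\sim B'}(u_B-u_{B'})^2\le\omega^{-C\varepsilon}\mathcal E_0(u),\tag{15}
$$

where the second sum runs over adjacent deep boxes.

Let $x,y\in B\cup B'$ with $|x-y|\ge n_0$. By (A5), the image term in (11) is less than half the direct term, and $\eta^2|\mathcal G_{xy}|^2\ge cp\,\omega^\varepsilon\ell_-^{-d}$. By Lemma 1(a), for each $x$ the same lower bound holds for $c_{xy}$, with a smaller $c$, for all but a fraction $o(1)$ of the sites $y\in B\cup B'$. Any two sites of $B\cup B'$ thus have at least half of that set as common well connected neighbors. Averaging over these two-step paths proves (15) with the first sum restricted to deep boxes.

Now let $x\in\mathcal I$ lie outside the deep boxes. By (12), the sites outside the deep boxes contribute only $\prec p\,\omega^\varepsilon$ to $\eta^2\|\mathcal G\delta_x\|^2\simeq p$. By (A3) and Lemma 1(a), $x$ therefore has conductance at least $p/2$ to deep sites $y$ within distance $\ell_+$. Write

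$$
u_x-u_{B(x)}=(u_x-u_y)+(u_y-u_{B(y)})+(u_{B(y)}-u_{B(x)}),
$$

square, multiply by $c_{xy}$ and sum. We have $\sum_xc_{xy}\le2p$, and $B(x)$ and $B(y)$ are $O(\omega^{-2\varepsilon})$ grid steps apart. The part of (15) already proved then gives the rest.

**Proof of (14).** The resistance between any two vertices of the grid of deep boxes, with unit edges, is $O(\log N)$. Also $p\ell^d\ge c\omega^{-2}$. So (15) gives

$$
\max_{B,B'}(u_B-u_{B'})^2\le\omega^{2-C\varepsilon}\mathcal E_0(u).
$$

Lemma 1(c) and (15) give $\sum_xc_{xR}u_{B(x)}^2\le3\mathcal E_0(u)$. Hence some deep box has $u_B^2\le C\mathcal E_0(u)/\mathcal C$. The same argument at the left bath bounds $(u_L-u_B)^2$ for some $B$. Thus $u_L^2$ and all the $u_B^2$ are at most $C\omega^{\varepsilon_0}\mathcal E_0(u)$. Splitting $u_x$ into $u_x-u_{B(x)}$ and $u_{B(x)}$, we obtain for every $f$

$$
X_0(f)\le\omega^{-C\varepsilon}p^{-1}\|P_{\mathcal I}f\|_2^2+C\omega^{\varepsilon_0}\|f\|_1^2 .\tag{16}
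$$

To improve the first coefficient, write $\mathcal E_0=\Pi-\mathsf c$. Here $\mathsf c$ is the matrix of conductances, with $\mathsf c_{LL}=0$, and $\Pi$ is the diagonal matrix of total conductances. Then

$$
X_0=\Pi^{-1}+\Pi^{-1}\mathsf c\,\Pi^{-1}+\Pi^{-1}\mathsf c\,X_0\,\mathsf c\,\Pi^{-1}.
$$

Let $f$ be supported in $\mathcal I$. By Lemma 1(a), the first term gives at most $(1+\beta^{15})\|f\|_2^2/p$.

In the second term, split the entries $|G^0_{xy}|^2$ at the threshold $\omega\rho^2$. By Lemma 1(b), the large entries have row sums $\prec\omega^{1-4\varepsilon}\lambda^{-2}$. This term is therefore at most $\omega^{1-5\varepsilon}\|f\|_2^2/p+C\omega\|f\|_1^2$.

For the third term apply (16) to $f'=\mathsf c\,\Pi^{-1}f$. We have $\|f'\|_1\le\|f\|_1$ and, by Lemma 1(b), $\|P_{\mathcal I}f'\|_2^2\prec p\,\omega^{2-4\varepsilon}\|f\|_1^2$. This proves (14).

**The resistance.** Put $I=1/\mathcal R$. Choose a trial voltage $h$ with $h_L=1$ and $h_R=0$. On $\mathcal I$ let it equal $1-I/\mathcal C$ within $2\ell_+$ of the left wall and $I/\mathcal C$ within $2\ell_+$ of the right wall, and let it be linear in $x_1$ in between. Since $\ell_+/N\le\omega^{\varepsilon_0/2}$, its slope has magnitude $\simeq I/(\sigma N')$. Lemma 1(c,d) and (A2) give

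$$
\mathcal E_0(h)\simeq\frac{2I^2}{\mathcal C}+\frac{I^2N}{\sigma N'}=I .
$$

Let $u$ minimize $\mathcal E_0$ subject to $u_L=1$, and put $v=h-u$. The maximum principle gives $|v|\le1$, and

$$
\mathcal E_0(h)-\mathcal E_0(u)=\mathcal E_0(v)=\sum_{x\in\mathcal I}(\mathcal E_0h)_xv_x .
$$

Up to negligible terms, the charge $\mathcal E_0h$ has two parts near the left wall. The contact gives $-c_{xL}I/\mathcal C$, with total $\simeq-I$. The corner of $h$ gives a function of $x_1$ with total $\simeq I$ and size $O(p\ell_+I/(\sigma N'))$. The right wall is the same with opposite signs.

By Lemma 1(c) we can therefore write $\mathcal E_0h=f+f'$ on $\mathcal I$, with $\|f'\|_1\le\omega^cI$. The main part $f$ depends only on $x_1$, is supported at depth at most $3\ell_+$, has zero total near each wall, and obeys $|f|\le\omega^{-C\varepsilon}I/(N'\ell)$.

Near each wall and in each column of boxes, we may subtract from $v$ its mean on the first deep box without changing $\langle f,v\rangle$. Then (15) gives

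$$
\langle f,v\rangle^2\le\omega^{-C\varepsilon}\frac{I^2}{pN'\ell}\,\mathcal E_0(v)\le\omega^{-C\varepsilon}\frac\ell N\,I\,\mathcal E_0(v).
$$

It follows that $\mathcal E_0(v)\le\omega^cI$ for some $c>0$, and so $1/(X_0)_{LL}=\mathcal E_0(u)\simeq I$. ∎

### C. Restoring the disorder

**The interpolation:** We need a bounded martingale $V(t)$, $0\le t<\lambda^2$, whose predictable bracket is exactly $t$ and which converges to a given potential $V$. For symmetric binary masses the parabolic martingale $V(t)=\pm\sqrt t$ [19] has these properties.

For a general distribution, observe $uV+B_u$, where $B$ is an independent Brownian motion, as in stochastic localization [20]. The conditional variance of $V$ is continuous in $u$ and tends to zero. Let $V(t)$ be the conditional mean of $V$ at the first time this variance falls below $\lambda^2-t$. Then $V(t)$ and $V(t)^2-t$ are martingales, $V(0)=0$, $|V(t)|\le C\omega^2$, and

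$$
\mathbb E\,(V-V(t))^2=s,\qquad s:=\lambda^2-t .
$$

Take independent copies for the sites of $\mathcal I$, and define

$$
G=G^t=\big(\mathcal V-\omega^2-VP_{\mathcal B}-(V(t)+sg)P_{\mathcal I}-\Sigma P\big)^{-1}.
$$

At $t=0$ this is the matrix $G^0$ of Sec. IV A. Its damping is $\hat\eta=s\rho P_{\mathcal I}+\Gamma P$. Let $\mathcal E$ and $X$ be the associated network form and its inverse. We follow the flow down to $s_*=\omega^{D_*}$, where $D_*$ is an arbitrarily large constant.

**Proposition.** *With overwhelming probability, for all $s\ge s_*$ and $x,y\in\mathcal I$,*

$$
|G_{xx}-g|\le\beta^4\rho,\qquad |G_{xy}|\le\omega^{-1/10},\tag{17}
$$

$$
(1-\beta^2)\hat X\le X\le(1+\beta^2)\hat X,\qquad \hat X:=X_0+\rho^{-2}\big(s^{-1}-\lambda^{-2}\big)P_{\mathcal I}.\tag{18}
$$

The entry $\hat X_{LL}$ does not depend on time, so (18) says that the resistance is preserved.

*Proof.* On $\mathcal I\times\mathcal I$ define $F_{xy}=|G_{xy}|^2$ and $K_{xy}=G_{xy}^2$, and put $Q_x=(F^2)_{xx}$.

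The Hermitian part of the initial matrix $K_0$ has entries $(\operatorname{Re}G^0_{xy})^2-(\operatorname{Im}G^0_{xy})^2$. The subtracted matrix is positive semidefinite by the Schur product theorem. The first matrix has row sums at most $2/(3\lambda^2)$ by Lemma 1(b). Hence $\|(1-tK_0)^{-1}\|\le3$. The matrix $\hat K=K_0(1-tK_0)^{-1}$ therefore satisfies $\partial_t\hat K=\hat K^2$ and $\|\hat K\|\le6\lambda^{-2}$.

To (17) and (18) we add the conditions

$$
\|K-\hat K\|\le\beta^2/s,\qquad Q_x\le\hat Q:=\beta^{12}\rho^2/s .\tag{19}
$$

All of them hold strictly at $t=0$. Stop the flow when one of them first fails. We shall improve each bound up to and including the stopping time, so that with overwhelming probability no stopping occurs. When the bound to be proved depends on $s$, we apply (6) at the $O(\log(1/\omega))$ dyadic values of $s$.

**Bounds before stopping.** Put $\rho_x=\operatorname{Im}G_{xx}\le2\rho$, and let $D_x$ be the diagonal matrix with entries $G_{xy}1_{y\in\mathcal I}$. By (4), the row sums of $F$ are at most $2/s$, and $\|P_{\mathcal I}GP_{\mathcal I}\|\le1/(s\rho)$. Moreover $\|D_xGD_x\|_{\rm HS}^2=(F^3)_{xx}\le2\hat Q/s$. Since $|\operatorname{Im}G_{xy}|\le|G_{xy}|$, this gives

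$$
\|D_xG\hat\eta^{1/2}\|^2=\|D_x(\operatorname{Im}G)D_x^*\|\le\frac{2\beta^6\rho}{s},\qquad \|D_xGP_{\mathcal I}\|^2\le\frac{2\beta^6}{s^2}.\tag{20}
$$

From (14), (18) and $\mathcal R\le\beta^{14}$ we have, for every $f$,

$$
X(f)\le\frac C{s\rho^2}\|P_{\mathcal I}f\|_2^2+C\beta^{14}\|f\|_1^2 .\tag{21}
$$

If $f$ is supported in $\mathcal I$, the first constant can be taken to be $1+2\beta^2$. For such $f$, insert $u=f/(s\rho^2)$ in the inequality $X(f)\ge2\langle f,u\rangle-\mathcal E(u)$. This gives

$$
\rho^2X(f)\ge(1-\beta^4)\|f\|_2^2/s+\langle f,Ff\rangle .
$$

Comparing the two bounds at $f=F\delta_x$ yields the improved estimate

$$
(F^3)_{xx}\le C\beta^2\hat Q/s .\tag{22}
$$

**Itô's formula.** A jump $\xi$ of $V_w$ changes $G_{xy}$ by exactly $\tau G_{xw}G_{wy}$, where

$$
\tau=\frac{\xi}{1-\xi G_{ww}},\qquad |\xi|\le C\omega^2 .
$$

The $V_w$ are independent and have bracket $t$. Drifts and brackets per unit time are therefore sums over $w\in\mathcal I$ of terms divided by $\xi^2$ and averaged over a predictable probability law for $\xi$. The continuous part corresponds to $\xi=0$.

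Including the explicit time dependence, the drift of $G_{xy}$ is $\sum_we_wG_{xw}G_{wy}$, where

$$
e_w=G_{ww}-g+O(\omega^2|G_{ww}|^2),\qquad |e_w|\le2\beta^4\rho .
$$

So, for each observable below, we obtain the drift from the increment as follows. In the term linear in $\tau$ we replace $\tau$ by $e_w$. The higher terms are divided by $\xi^2$ and averaged.

**(i) Entries.** The martingale part of $G_{xy}$ has bracket density at most $C(F^2)_{xy}\le C\hat Q$ and jumps at most $C\omega^{9/5}$. By (6) it is $\prec\beta^6\rho$. The drift is $O(\beta^4\rho/s)$. This improves the second bound in (17).

The vector $r_x=G_{xx}-g$ obeys $r_t=\int_0^tKr\,dt'+b_t$ with $\sup_t\|b_t\|_\infty\prec\beta^6\rho$. Choose a constant $q\ge2$ such that $|\Lambda|^{1/q}\le\beta^{-1}$, which is possible by (7). Interpolating between (19) and the row sum bound gives

$$
\|K\|_{q\to q}\le Cs^{-1}(s/\lambda^2+\beta^2)^{2/q}.
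$$

The integral of the right side over $s_*\le s\le\lambda^2$ is bounded. Gronwall's inequality in the $q$-norm gives $\|r\|_\infty\prec\beta^5\rho$, which improves the first bound in (17).

**(ii) The matrix $K$.** Its increment is $2\tau D_wGD_w+\tau^2(K\delta_w)(K\delta_w)^T$. The linear term gives a drift with entries $2G_{xy}(GeG)_{xy}$, where $e$ is diagonal and supported in $\mathcal I$. By Cauchy–Schwarz and (4), its absolute row sums are $O(\beta^4/s^2)$. The total drift is thus $K^2+O(\beta^4/s^2)$ in operator norm.

By (20) and $\sum_wD_wD_w^*\le2/s$, the bracket density of the linear term is $O(\beta^6/s^3)$. That of the quadratic term is $O(\omega^4\hat Q/s^2)$, which is smaller. The jumps are $O(\omega^2/s)$. So the martingale part is $\prec\beta^3/s$. Using (19) for the term $(K-\hat K)^2$, we get

$$
\|K_t-\hat K_t\|\le12\lambda^{-2}\int_0^t\|K-\hat K\|\,dt'+b'_t,\qquad b'_t\prec\beta^3/s .
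$$

Since $t\le\lambda^2$, Gronwall's inequality gives $\|K-\hat K\|\prec\beta^3/s$.

**(iii) Fourth moments.** Put $a=D_xGD_x^*F\delta_x$. The increment of $Q_x$ is

$$
4\operatorname{Re}(\tau a_w)+O\big(|\tau|^2F_{xw}(F^2)_{xw}+|\tau|^4F_{xw}^2Q_w\big).
$$

By (20) and (22),

$$
\|a\|_1\le\sqrt{2/s}\;\|D_xGP_{\mathcal I}\|\,\hat Q^{1/2}\le\frac{C\hat Q}{\beta^3\rho s},\qquad \|a\|_2^2\le(F^3)_{xx}Q_x\le\frac{C\beta^2\hat Q^2}{s}.
$$

The drift is therefore at most

$$
C\big(\beta^4\rho\|a\|_1+(F^3)_{xx}+\omega^4\hat Q^2\big)\le C\beta\hat Q/s .
$$

Hölder's inequality gives $|a_w|\le|G_{xw}|\hat Q$, so the jumps are at most $\omega\hat Q$. The bracket density is $O(\beta^2\hat Q^2/s)$. For the remainder term this follows by multiplying its largest jump by its absolute drift. Since $\int_0^t(\hat Q/s)\,dt'\le\hat Q$ and initially $Q_x\le\beta^2\hat Q$, we conclude that $Q_x\prec\beta\hat Q$.

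**(iv) The network.** The increment of the energy is $\delta\mathcal E=\operatorname{Re}(\tau Y_w)+|\tau|^2S_w$, where

$$
\begin{aligned}
Y_w(u)&=\sum_{a,b}\eta_a\eta_b\,\overline{G_{ab}}\,G_{aw}G_{wb}(u_a-u_b)^2,\\
S_w(u)&=\tfrac12\sum_{a,b}\eta_a\eta_b|G_{aw}|^2|G_{wb}|^2(u_a-u_b)^2 .
\end{aligned}
$$

For a constant $k$, let $M_w(k)=\sum_a\eta_a|G_{aw}|^2(u_a-k)^2$, and write $M_w=M_w(u_w)$. Expand $(u_a-u_b)^2$ in the variables $u-k$. In $Y_w$, the square terms are summed by the identity in (4), and the cross term is bounded by the norm inequality in (4). This gives

$$
|Y_w(u)|\le4M_w(k),\qquad 0\le S_w(u)\le\rho_wM_w(k),\qquad S_w(u)=\rho_wM_w-\frac{(\mathcal Eu)_w^2}{(s\rho)^2}.\tag{23}
$$

Also $\sum_a\eta_aM_a=2\mathcal E(u)$, so that $\sum_{w\in\mathcal I}M_w\le2\mathcal E(u)/(s\rho)$.

The decrease of the weights $\eta_a$ contributes $-\rho\sum_wM_w$ to the drift. This cancels the leading part of $\sum_wS_w$, and leaves

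$$
\text{drift of }\mathcal E=-(s\rho)^{-2}\mathcal EP_{\mathcal I}\mathcal E+O(\beta^4/s)\,\mathcal E,\tag{24}
$$

with the error understood as a quadratic form bound.

To bound the jumps, put $f_a=\eta_a|G_{aw}|^2u_a$. Throughout, charges on the face $L$ are summed and those on $R$ are dropped. We have

$$
\langle f,u\rangle=M_w(0),\qquad \|P_{\mathcal I}f\|_2^2\le s\rho\,\omega^{-1/5}M_w(0),\qquad \|f\|_1^2\le2\rho M_w(0).
$$

Thus (21) gives $M_w(0)\le C\omega^{-1/5}\rho^{-1}\mathcal E(u)$. By (23), each jump obeys $\pm\delta\mathcal E\le\omega^{1/2}\mathcal E$.

For the bracket, the matrix $Y_w$ acts as

$$
(Y_wu)_a=2\eta_aG_{aw}Z_{aw},\qquad Z_{aw}=\sum_b\eta_b\overline{G_{ab}}(u_a-u_b)G_{bw}.
$$

For fixed $a$, the vector $Z_{a\cdot}$ equals $G\hat\eta^{1/2}$ applied to a vector of squared norm $M_a$. So (4) and (20) give

$$
\sum_{w\in\mathcal I}|Z_{aw}|^2\le\frac{M_a}{s\rho},\qquad \sum_{w\in\mathcal I}F_{aw}|Z_{aw}|^2\le\frac{2\beta^6\rho}{s}M_a,
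$$

the second bound being for $a\in\mathcal I$. Summing over $a$, and using Cauchy–Schwarz for the 1-norm, we obtain

$$
\sum_w\|P_{\mathcal I}Y_wu\|_2^2\le C\beta^6\rho^2\mathcal E(u),\qquad \sum_w\|Y_wu\|_1^2\le C\mathcal E(u)/s .
$$

In addition, (23) gives $\sum_wS_wXS_w\le C\omega^{-1/5}\mathcal E/s$, and this term carries an extra factor $O(\omega^4)$. Together with (21), these bounds show that

$$
\sum_w\big\langle\xi^{-2}\,\delta\mathcal E\,X\,\delta\mathcal E\big\rangle_\xi\le C\beta^6\mathcal E/s ,\tag{25}
$$

where $\langle\cdot\rangle_\xi$ is the average over the jump law.

After a jump the inverse is $X'=X-X\,\delta\mathcal E\,X+X\,\delta\mathcal E\,X'\,\delta\mathcal E\,X$, with $X'\le2X$. By (24) and (25), the drift of $X$ is

$$
(s\rho)^{-2}P_{\mathcal I}+O(\beta^4/s)X=\partial_t\hat X+O(\beta^4/s)X .
$$

Fix a dyadic value $s_1$, and let $\hat X_1$ be the value of $\hat X$ there. Since $\hat X$ increases with time, $X\le2\hat X_1$ for $s\ge s_1$. Conjugated by $\hat X_1^{-1/2}$, the martingale part of $X$ has jumps $O(\omega^{1/2})$ and, by (25), bracket density $O(\beta^6/s)$. Hence

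$$
\|\hat X_1^{-1/2}(X-\hat X)\hat X_1^{-1/2}\|\prec\beta^3\qquad(s\ge s_1).
$$

Finally, $\mathcal E_0\le2\Pi$ gives $X_0\ge P_{\mathcal I}/(3p)$. Therefore $\hat X_1\le4\hat X$ for $s_1\le s\le2s_1$. This improves (18) and completes the proof. ∎

**Proof of Theorem 1.** At $s=s_*$, the Proposition and Lemma 2 give $X_{LL}\simeq\mathcal R$. The quantity $1/X_{LL}$ is the minimum of $\mathcal E(u)$ subject to $u_L=1$. Keeping only the terms that join $L$ to $R$ gives a lower bound for it, and taking $u=0$ on $\mathcal I$ gives an upper bound. Hence

$$
0\le X_{LL}^{-1}-\Gamma^2\|P_LGP_R\|_{\rm HS}^2\le2s_*\rho^2|\Lambda| .
$$

By Chebyshev's inequality, $|V_x-V_x(t)|\le s_*^{1/3}$ for all $x\in\mathcal I$, except with probability $|\Lambda|s_*^{1/3}$. The true operator in (1) then differs from the current one by a matrix supported in $\mathcal I$, of norm at most $2s_*^{1/3}$.

By (17) and (4), $\|P_{\mathcal I}GP_{\mathcal I}\|\le|\Lambda|\omega^{-1/10}$ and $\Gamma\|PGP_{\mathcal I}\|_{\rm HS}^2\le2\rho|\Lambda|$. The resolvent expansion therefore converges, and it changes $\Gamma P_LGP_R$ by $O(|\Lambda|s_*^{1/3})$ in Hilbert–Schmidt norm. Since $D_*$ is arbitrary and $\mathcal R\le1$, we obtain $N'T_N/4\simeq1/\mathcal R$ with overwhelming probability. ∎

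### D. Integration over frequency

**Proof of Theorems 2 and 3.** Choose $\theta<1/(d+1)$ close to $1/(d+1)$. Theorem 1 applies uniformly for $N^{-\theta}\le\omega\le N^{-\alpha}$. By Fubini's theorem and Markov's inequality, with overwhelming probability it fails only on a set of frequencies of measure at most $N^{-2}$. Since $T_N\le1$, this set is harmless. On the remaining frequencies,

$$
T_N(\omega)\simeq\frac4d\,\frac{\nu_d\gamma\,\omega^{d+1}}{1+(\omega/\omega_c)^{d+3}} .\tag{26}
$$

By Appendix B, the frequencies below $N^{-\theta}$ contribute $O(N^{-(d+1)\theta})$. For $\theta$ close enough to $1/(d+1)$, this is smaller than $\omega_c^{d+2}$ by a power of $N$. The integrals of the right side of (26) below $N^{-\theta}$ and above $N^{-\alpha}$ are also smaller by a power. Now

$$
\int_0^\infty\frac{y^{d+1}\,dy}{1+y^{d+3}}=\frac{\pi}{(d+3)\sin\frac\pi{d+3}},
$$

and (9) follows.

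If $\Gamma\asymp\omega^r$, then (7) holds for $\omega\asymp N^{-1/(d+r+2)}$, and (8) gives $T_N\asymp\omega^{d+r}$ there. Integrating over one octave gives $J\ge c\,\Delta T\,N^{-(d+r+1)/(d+r+2)}$, which is the last claim of Theorem 2.

For (10), insert the weight $\phi\le1$. The main term has order $\min(\Theta,\omega_c)^{d+2}$, which again exceeds $N^{-(d+1)\theta}$ by a power if $\theta$ is close enough to $1/(d+1)$. Frequencies above $N^{-\varepsilon_0/2}$ are negligible, because $T_N\le1$ and $\phi$ decays exponentially. ∎

## V. Discussion

The table compares our results for fixed boundaries with those of [1].

| | $d=2$ | $d=3$ |
|---|---|---|
| $J$, predicted in [1] | $N^{-1}(\ln N)^{-1/2}$ | $N^{-1}$ |
| $J$, numerical fit in [1] | $N^{-0.75}$ | $N^{-0.75}$ |
| $J_{\rm ac}/\Delta T$, proved here | $\dfrac{(\gamma/4)^{1/5}}{5\sin(\pi/5)}(\Delta^2N)^{-4/5}$ | $\dfrac29\Big(\dfrac\gamma{4\pi}\Big)^{1/6}(\Delta^2N)^{-5/6}$ |

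The main conclusions are as follows.

(i) Low frequency phonons obey Ohm's law with contact resistances, sample by sample, at any fixed strength of bounded mass disorder. The dominant modes have $N/\ell\asymp\omega_c^{-2}$, so they are diffusive rather than ballistic.

(ii) Fixed boundaries do not restore Fourier's law. More opaque contacts weaken the divergence of $\kappa$, but it survives for every exponent $r\ge1$. The constant in (9) depends on the friction $\gamma$ at all sizes.

(iii) For quantum baths, (10) gives the full conductance. It grows as $\Theta^{d+2}$ below $\omega_c$. Above $\omega_c$, within the range of Theorem 3, it has a plateau at the value of $J_{\rm ac}/\Delta T$ given by (9).

(iv) For classical baths, (9) is an asymptotic equality for the acoustic current and a lower bound for the total current. It is the asymptotic value of the total current exactly when the frequencies above $N^{-\alpha}$ contribute $o(N^{-(d+2)/(d+3)})$. This is expected if those modes are diffusive or localized, as assumed in [1], but we have not proved it. We also make no claim about pinned crystals or free boundaries.

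## Appendix A: The lattice Green's function

Let $E(k)=\sum_j(2-2\cos k_j)$ and

$$
g_z(x)=\int_{[-\pi,\pi]^d}\frac{e^{ik\cdot x}}{E(k)-z}\,\frac{dk}{(2\pi)^d}.
$$

Below, $|z-z_0|\le\eta/2$. Near zero, the density of states is $\pi^{-1}\nu_dE^{d/2-1}$ times a smooth function equal to $1$ at $E=0$. Hence

$$
|g|\prec1,\qquad \rho\simeq\nu_d\omega^{d-2},\qquad |g_z(0)-g|\prec\omega^2\rho .\tag{A1}
$$

The mean of $\sin^2k_1$ on the surface $E=\omega^2$ is $\simeq\omega^2/d$. Integrating across the peak of width $\eta$, with Parseval's identity for the second formula, gives

$$
\operatorname{Im}\,[g_{z_0}(0)-g_{z_0}(2e_1)]\simeq\frac{2\omega^2\rho}d,\qquad \frac{\eta^2}2\sum_xx_1^2|g_{z_0}(x)|^2\simeq\frac{\omega^2\rho}{d\eta}=\sigma .\tag{A2}
$$

An imaginary shift of one component of $k$ by $c/\ell$ changes $E(k)$ by less than $|E(k)-z|/2$. Therefore

$$
|g_z(x)|\le2\eta^{-1}(1+o(1))^{}\cdot C\,e^{-c|x|/\ell}\le C'\eta^{-1}e^{-c|x|/\ell}.\tag{A3}
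$$

We also need the pointwise estimates

$$
|g_z(x)|\prec\min\{1,\ \omega^{(d-3)/2}|x|^{-(d-1)/2}\},\tag{A4}
$$

$$
|g_z(x)|=\frac{\omega^{d-2}}{2(2\pi\omega|x|)^{(d-1)/2}}\Big(e^{-|x|\operatorname{Im}z/(2\omega)}+o(1)\Big),\qquad |x|\ge n_0 .\tag{A5}
$$

To prove them, put $\varrho=\omega|x|$ and insert a smooth cutoff $\chi(E/\omega^2)$, equal to $1$ near $1$ and supported in $[1/4,4]$. The complementary symbol has derivatives of order $n$ bounded by $C_n(\omega+|k|)^{-2-n}$. A dyadic decomposition bounds its contribution by $C\log(1/\omega)(1+|x|)^{2-d}$, and by $C\omega^{d-2}\varrho^{-2}$ when $\varrho\ge1$.

The part with the cutoff is $\prec\omega^{d-2}$. For $\varrho\ge1$, rescale $k$ by $\omega$. The surfaces $E=\omega^2r^2$ then converge smoothly to spheres, so stationary phase [21] applies uniformly. It expresses this part as

$$
\omega^{d-2}\varrho^{-(d-1)/2}\sum_\pm\int\frac{a_\pm(r)\,e^{\pm i\varrho h(r)}}{r^2-z/\omega^2}\,dr .
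$$

Here $h(r)=r+O(\omega^2)$ together with its derivatives. The amplitudes are uniformly smooth, and $|a_\pm(1)|=(2\pi)^{-(d+1)/2}(1+O(\omega^2+\varrho^{-1}))$. Taking absolute values proves (A4).

For (A5), use $h$ as the integration variable. The integrand is a smooth function divided by a simple pole, up to an error whose integral is $\prec\eta/\omega^2$. The term with the plus sign gives the residue, and the other term gives none. The remaining error is $O(\varrho^{-1}+\eta/\omega^2)$. This proves (A5).

On the slab, the momentum spacing is much smaller than $1/\ell$, so sums of $|E(k)-z_0|^{-1}$ are comparable to integrals. We have $\int|E-z_0|^{-1}dk\prec1$ and, uniformly in the transverse momentum, $\int_0^\pi k_1|E-z_0|^{-1}dk_1\prec1$. The eigenfunctions of $\mathcal V$ contain the factor $\sin k_1n$, and $\sin^2k_1n\le k_1n$. With $P_n$ the projection on a plane of depth $n$, it follows that

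$$
\|A\delta_x\|^2\prec1,\qquad \|P_nA\|^2\prec n .\tag{A6}
$$

Finally, at fixed transverse momentum $k_\perp$, the element of $\mathcal G$ between the planes $1$ and $n$ is

$$
\frac{\sin\vartheta(N+1-n)}{\sin\vartheta(N+1)},\qquad 2-2\cos\vartheta=z_0-E(0,k_\perp).
$$

Always $\operatorname{Im}\vartheta\ge c/\ell$, so its modulus is at most $Ce^{-n\operatorname{Im}\vartheta}$. For $|k_\perp|\ge3\omega$ we have $\operatorname{Im}\vartheta\ge c|k_\perp|$. Summing over $k_\perp$ gives

$$
\|P_L\mathcal G\delta_x\|^2\le C(\omega^{d-1}+x_1^{1-d}).\tag{A7}
$$

## Appendix B: The lowest frequencies

Let $\Sigma=i\gamma\omega$ and $10/N\le\Omega\le1/10$. We show that, for every configuration of the masses,

$$
\int_0^\Omega T_N(\omega)\,d\omega\le C\Omega^{d+1}.\tag{B1}
$$

Let $S$ consist of the first $\lceil2/\Omega\rceil$ planes. Let $\chi(x_1)$ decrease linearly from $1$ at $x_1=1$ to $0$ at $x_1=1/\Omega$, and vanish beyond. For $y\in R$ and $\omega\le\Omega$, pair the equation for $\psi=G\delta_y$ with $\chi^2\psi$ and take real parts. Since $P_L\le\mathcal V$, this gives

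$$
\|P_L\psi\|^2\le\langle\chi\psi,\mathcal V\chi\psi\rangle\le C\Omega^2\|P_S\psi\|^2 .
$$

Summing over $y$ and using (4), we obtain

$$
N'T_N(\omega)\le C\Omega^2\,\omega\operatorname{Tr}\big(P_S\operatorname{Im}G(\omega)\big).
$$

The function $G(\omega)$ is rational, has no poles in the closed upper half plane, and is $O(\omega^{-2})$ at infinity. It therefore satisfies the dispersion relation

$$
G(i\Omega)=\frac2\pi\int_0^\infty\frac{\omega\operatorname{Im}G(\omega)}{\omega^2+\Omega^2}\,d\omega .
$$

Subtracting the same relation at $2\Omega$ gives

$$
\int_0^\Omega N'T_N\,d\omega\le C\Omega^4\operatorname{Tr}\big[P_S\,G(i\Omega)\,(3\Omega^2\mathcal M+\gamma\Omega P)\,G(2i\Omega)\big].
$$

By the maximum principle, the entries of $G(i\Omega)$ and $G(2i\Omega)$ lie between $0$ and those of $(\mathcal V+m_-\Omega^2)^{-1}$, where $m_-$ is the smallest possible mass. In $d=2,3$, the rows of this matrix have squared norm at most $C\Omega^{d-4}$. The trace is thus at most

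$$
C(\Omega^2|S|+\Omega N')\Omega^{d-4}\le CN'\Omega^{d-3},
$$

which proves (B1).
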